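\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
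\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\rd}{\mathrm{d}}

\numberwithin{equation}{section}

\begin{document}

\title[Failure of positivity of the CM line bundle]{On the failure of positivity of the CM line bundle for K-stable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CM line bundle is ample on the moduli space of K-polystable Fano varieties, and the K-moduli conjecture predicts the same for every polarization. We disprove this in each dimension $n\ge 2$, by constructing complete families of K-stable manifolds which have maximal variation and trivial CM line bundle. In higher dimensions, every smooth complete toric variety is the base of such a family. Hence K-stable manifolds do not in general have quasi-projective moduli, whichever line bundle is used.

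The proof rests on a lower bound for the Futaki invariants of all test configurations of certain toric fibrations over curves.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
All varieties in this paper are defined over $\bC$.

\subsection{Positivity of CM line bundle for general polarizations}

Building on \cite{CP21}, Xu and Zhuang \cite[Theorem 1.1]{XZ20} proved that the CM line bundle is ample on each proper subspace of the Fano K-moduli space whose points are reduced uniformly K-stable. The uniformity assumption was removed in \cite{LXZ22}, where the whole moduli space is also shown to be proper. The hypothesis which remains is that the polarization is anticanonical. Odaka's K-moduli conjecture (see \cite[Conjecture 3.1]{Odk13} and \cite[Conjecture 1.1]{Hat26}) predicts that it can be removed too. In particular, it contains the following statement.

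\begin{conj}\label{c-pos}
Let $f\colon (X,L)\to S$ be a family of K-polystable polarized varieties over a proper base, in which each isomorphism class occurs finitely often. Then the CM line bundle $\lambda_f$ is ample. In particular, $S$ is projective.
\end{conj}

Outside the Fano case, positivity is known for canonically polarized varieties \cite{PX17}, for specially K-stable varieties \cite{Hat23}, and for manifolds with constant scalar curvature K\"ahler (cscK) metrics \cite{FS90, DN18}. By \cite{Tru26}, the last class contains all uniformly K-stable manifolds. Thus in the smooth case the question is whether uniformity can be dropped, as it can for Fano varieties. We show that it cannot.

\begin{thm}\label{t-main1}
Let $n\ge 2$ and $r\ge 1$, and put $S=\bP^r$. There is a smooth polarized family $f\colon (X,L)\to S$ of relative dimension $n$ such that
\begin{enumerate}
\item every fiber $(X_s,L_s)$ is K-stable, and $\Aut^0(X_s)$ is trivial;
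\item every fiber is isomorphic to only finitely many others, even if the polarizations are taken up to numerical equivalence;
\item $\lambda_f=0$ in $\Pic(S)_\bQ$.
\end{enumerate}
\end{thm}

By restriction, any projective variety can serve as the base. The range $n\ge 2$ is optimal: a complete non-isotrivial family of smooth curves has positive CM degree, by Arakelov's theorem and the Hodge index theorem.

One might still hope that some other line bundle polarizes the moduli space, or that Conjecture \ref{c-pos} holds once K-stability is required of the entire numerical class of $L_s$. Our second theorem excludes both possibilities.

\begin{thm}\label{t-main2}
Let $S$ be a smooth complete toric variety, not necessarily projective. There is a smooth polarized family $f\colon (X,L)\to S$ with the properties $(1)$--$(3)$ of Theorem \ref{t-main1}, such that each $X_s$ is K-stable with respect to every $\bQ$-line bundle numerically equivalent to $L_s$.
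\end{thm}

If $S$ has Picard number $\rho\ge 2$, the fibers have dimension $\dim S+2\rho+1$. For instance, $S$ may be a threefold without any non-trivial nef line bundle \cite{FP05}.

\begin{cor}\label{c-nonproj}
K-stable polarized manifolds of dimension $12$ do not admit a coarse moduli space whose connected components are quasi-projective. This holds whether polarizations are taken up to isomorphism or up to numerical equivalence.
\end{cor}

\begin{rem}
Families with negative CM degree were found in \cite{FR06}, but their fibers are unstable. Koll\'ar \cite{Kol06} realized smooth toric varieties as moduli spaces of polarized manifolds, with no stability condition imposed; Theorem \ref{t-main2} is modelled on his statement. Liu \cite{Liu26} recently constructed a K-polystable fivefold without cscK metric, using a degeneration with an irrational parameter as in \cite{ACGT08}. Our degenerations are rational, and fail to be test configurations for another reason: their polarization is nef but not semiample. All our fibers are uniruled and irregular. We do not know whether Conjecture \ref{c-pos} holds for rationally connected fibers.
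\end{rem}

\subsection{Overview of proof}

We start from a manifold $X_0$ fibered in toric varieties over a curve $C$ of positive genus, with a big and nef $\bQ$-line bundle $L_0$ whose Futaki character vanishes. As in Zariski's example \cite{Zar62}, $L_0$ is non-torsion of degree zero on certain sections of $X_0\to C$. There are three steps.

\medskip

\noindent Step 1: We bound from below the Futaki invariants of all test configurations of a variety whose section ring has the same leading terms as that of $X_0$, and we analyze the case of equality (Theorem \ref{t-criterion}). Passing to leading terms of a non-equivariant test configuration is an idea used in \cite{CS19, Liu26}, and the concave functions which appear are variants of those in \cite{BC11, WN12}. We combine this with Harder--Narasimhan filtrations, whose multiplicativity is exploited in \cite{CP21, XZ20}; here they are taken over $C$. This is done in Section \ref{s-tri}.

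\medskip

\noindent Step 2: We construct the combinatorial data of $(X_0,L_0)$, so that the sections of degree zero are any prescribed torus fixed sections. For surfaces we give explicit numbers. This is done in Section \ref{s-adm}.

\medskip

\noindent Step 3: We reglue $X_0$ by fiberwise translations. The line bundle becomes ample as soon as the regluing destroys all the sections of degree zero, while the CM line bundle stays trivial (Section \ref{s-fam}). In Section \ref{s-proof} we choose these sections so that Step 1 leaves no non-trivial test configuration with vanishing Futaki invariant.

\section{Preliminaries}

In this section, we fix our conventions and record two asymptotic formulas.

\subsection{Notation and conventions}

A polarization is an ample $\bQ$-line bundle, and $m$ always denotes a sufficiently divisible positive integer. We write $\{a\}=a-\lfloor a\rfloor$ and $a_+=\max(a,0)$. The zero sheaf has degree $0$.

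For a vector bundle $\cE$ on a smooth projective curve, let $\cE^+\subseteq\cE$ be the step of the Harder--Narasimhan filtration which collects the slopes $\ge 0$. It is nef, it contains the image of every nef bundle mapping to $\cE$, and it has the largest degree among the subsheaves of $\cE$. Tensor products and quotients of nef bundles are nef.

\subsection{K-stability and CM line bundle}

Let $(X,L)$ be a polarized manifold of dimension $n$ and $R_m=H^0(X,mL)$. Write $\dim R_m=a_0m^n+a_1m^{n-1}+\cdots$ and $\bar s=2a_1/a_0$. All test configurations are normal and relatively ample. A test configuration $(\cX,\cL)$ gives a $\bZ$-filtration $\cF$ of $\bigoplus R_m$, with total weight $w(m)=b_0m^{n+1}+b_1m^n+\cdots$, and
\[
\Fut(\cX,\cL)=(\bar s\,b_0-2b_1)/a_0 .
\]
We call $(X,L)$ \emph{K-stable} if $\Fut(\cX,\cL)>0$ for every non-trivial test configuration. The \emph{Duistermaat--Heckman measure} is the limit distribution of the weights of $\cF$ on $R_m$, divided by $m$.

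\begin{lem}[{\cite[\S 5 and Corollary B]{BHJ17}}]\label{l-BHJ}
There are finitely many valuations $v_i$ on $X$, each divisorial or trivial, and numbers $\varphi_i\in\bQ$, such that
\[
\cF^\lambda R_m=\{s\in R_m\mid v_i(s)+m\varphi_i\ge\lambda\text{ for all }i\}.
\]
The support of the Duistermaat--Heckman measure has minimum $\min_i\varphi_i$. If this measure is a Dirac mass, then $(\cX,\cL)$ is trivial.
\end{lem}

For a smooth polarized family $f\colon (X,L)\to S$ of relative dimension $n$, the Knudsen--Mumford expansion reads $\det f_*\cO_X(mL)=m^{n+1}B_0+m^nB_1+\cdots$ in $\Pic(S)_\bQ$. The \emph{CM line bundle} is
\[
\lambda_f=(n+1)!\,(\bar sB_0-2B_1).
\]
For $L=-K_{X/S}$ this is the line bundle of \cite{XZ20}.

\subsection{Divisorial polytopes}

Let $T$ be a torus of dimension $d=n-1$, with weight lattice $M$ and dual lattice $N$. Let $P\subseteq M_\bR$ be a lattice polytope of dimension $d$. Integrals over $P$ and over its facets are taken with respect to the Lebesgue measures normalized by the lattice (the counting measure on $\partial P$ if $d=1$). Let $C$ be a smooth projective curve of genus $g$, and $K=\bC(C)$.

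As in \cite{IS11}, a \emph{divisorial polytope} is a map
\[
P\ni x\mapsto D(x)=\sum_{q\in C}\Psi_q(x)\,q,
\]
where the $\Psi_q$ are concave, rational and piecewise affine, and almost all of them vanish. We require that $p:=\deg D$ is non-negative and not identically zero. For such a function $\Psi$ put $\kappa_\Psi=1-1/a$, where $a(x)$ is the least positive integer with $a\nabla\Psi(x)\in N$. This is defined almost everywhere. We set
\[
\kappa=2g-2+\sum_q\kappa_{\Psi_q},\qquad \cD_{m,\alpha}=\cO_C(\lfloor mD(\alpha/m)\rfloor)\subseteq K\quad(\alpha\in mP\cap M).
\]
On a domain where $\Psi_q$ is affine, $\{m\Psi_q(\alpha/m)\}$ is periodic in $\alpha$ with mean $\kappa_{\Psi_q}/2$. Hence for every affine function $h$,
\begin{equation}\label{e-RR}
\sum_{\alpha}\chi(\cD_{m,\alpha})\,h(\alpha/m)=m^n\int_Pph+\frac{m^{n-1}}2\Big(\int_{\partial P}ph-\int_P\kappa h\Big)+o(m^{n-1}).
\end{equation}
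In analogy with Donaldson's toric functional \cite{Don02}, we put
\[
\bF(h)=\int_{\partial P}ph-\int_P(\kappa+\bar sp)h,
\]
where the constant $\bar s$ is determined by $\bF(1)=0$.

\begin{defn}\label{d-adm}
We call $D$ \emph{admissible} if
\begin{enumerate}
\item $\bar s<0$;
\item $\bF(h)\ge0$ for all continuous convex $h$, with equality exactly when $h$ is affine;
\item either $g\ge2$, or else $g=1$, $P=[0,b]$, $p(b)>0$, $D(0)$ is non-torsion of degree zero, and all $\Psi_q$ have integral slope near $0$.
\end{enumerate}
\end{defn}

These conditions are preserved when $(P,D)$ is replaced by $(kP,kD(\cdot/k))$. For sufficiently divisible $k$, the polytope $kP$ has a unimodular triangulation \cite[Chapter III]{KKMS73}.

\begin{lem}\label{l-sum}
Assume that $P$ has a unimodular triangulation. Let $H=\phi^2$, where $\phi\ge0$ is continuous and concave on $P$. Then
\[
\sum_{\alpha\in mP\cap M}H(\alpha/m)\le m^d\int_PH+\frac{m^{d-1}}2\int_{\partial P}H+o(m^{d-1}).
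\]
\end{lem}

\begin{proof}
Identify each simplex with $\{0\le x_1\le\dots\le x_d\le1\}$ and subdivide it by the hyperplanes $mx_i\in\bZ$ and $m(x_i-x_j)\in\bZ$. Let $I_m$ denote piecewise affine interpolation on this subdivision. The hyperplane arrangement is symmetric about each point of $\frac1m\bZ^d$. So in $m^d\int I_mH$, a point in the interior of the simplex has weight $1$ and a point in the interior of a facet has weight $1/2$. Adding over the simplices, we get the asserted formula, as an equality, with $\int_PI_mH$ in place of $\int_PH$.

We have $0\le I_m\phi\le\phi$ by concavity. Thus on each small simplex $I_mH\le H+\sum_e\phi_e^2$, where $\phi_e$ is the increment of $\phi$ along an edge $e$ of that simplex. All edges lie on $O(m^{d-1})$ lines, on each of which $\phi$ has total variation at most $2\max\phi$. Also $\max|\phi_e|\to0$. So the sum of $\phi_e^2$ over all edges is $o(m^{d-1})$, and the lemma follows.
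\end{proof}

\section{K-stability of triangular models}\label{s-tri}

In this section, we prove the criterion by which all our examples will be shown to be K-stable.

\subsection{Definition and criterion}

Let $\ell\in N_\bR$ be injective on $M$, and order $M$ by $\ell$. Each non-zero element of $K[M]$ then has a \emph{leading} (largest) exponent and a leading coefficient. For a subsheaf $\cE\subseteq K[M]$, let $\cE_{\le\alpha}$ (resp. $\cE_{<\alpha}$) consist of the sections whose exponents are all $\le\alpha$ (resp. $<\alpha$). Taking the coefficient of $\chi^\alpha$ embeds $\cE_{\le\alpha}/\cE_{<\alpha}$ in $K$.

\begin{defn}
A \emph{triangular model} of $(D,\ell)$ consists of a projective manifold $X$, a fibration $\pi\colon X\to C$, a $\pi$-ample $\bQ$-line bundle $L$, and embeddings
\[
\cE_m:=\pi_*\cO_X(mL)\subseteq\bigoplus_{\alpha\in mP\cap M}K\chi^\alpha,
\]
compatible with multiplication, such that $(\cE_m)_{\le\alpha}/(\cE_m)_{<\alpha}=\cD_{m,\alpha}$ for all $\alpha\in mP\cap M$.
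\end{defn}

The torus need not act on $X$. By \eqref{e-RR} we have $a_0=\int_Pp$, and the two definitions of $\bar s$ agree.

\begin{thm}\label{t-criterion}
Let $(X,L)$ be a triangular model of $(D,\ell)$, with $D$ admissible and $L$ ample. Then $(X,L)$ is K-semistable. If it is not K-stable, there exists $0\ne\xi\in N_\bR$ with the following properties.
\begin{enumerate}
\item If $t>0$ and $\ell+t\xi$ attains its maximum on $P$ at a single vertex $v$, then $D(v)$ is $\bQ$-linearly equivalent to an effective divisor.
\item If $v$ is the vertex maximizing $\ell-t\xi$ for all $t\gg0$, then $p(v)>0$.
\end{enumerate}
\end{thm}

The proof occupies the rest of the section.

\subsection{Leading terms of a test configuration}

Fix a test configuration $(\cX,\cL)$, compactified over $\bP^1$. Let $\cY$ be an equivariant resolution dominating $\cX$ and $X\times\bP^1$, with induced map $\rho\colon\cY\to C$. We add to $\cL$ a large multiple of the central fiber and pass to multiples of $L$ and $\cL$. In this way we may assume that $\cL$ is an ample line bundle on $\cX$, that all $m\ge1$ are allowed, that $P$ has a unimodular triangulation, and that in the weight decomposition
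\[
\rho_*\cO_\cY(m\cL)=\bigoplus_{\lambda\ge0}\cE_m^\lambda
\]
we have $\cE^\lambda_m=\cE_m$ for $\lambda\le m$. The $\cE_m^\lambda$ form a decreasing multiplicative filtration of $\cE_m$, they vanish when $\lambda/m$ is large, and $H^0(\cE_m^\lambda)=\cF^\lambda R_m$.

The first higher direct image of $\cO_\cY$ on $\cX$ is supported in codimension at least two. Hence
\begin{equation}\label{e-h1}
\sum_\lambda h^1(\cE^\lambda_m)\le h^1(\cY,m\cL)=O(m^{n-1}),
\end{equation}
and therefore
\begin{equation}\label{e-w}
w(m)=\sum_{\lambda\ge1}h^0(\cE^\lambda_m)=\sum_{\lambda\ge1}\big(\deg\cE_m^\lambda-(g-1)\rk\cE^\lambda_m\big)+O(m^{n-1}).
\end{equation}

We define subsheaves $\cJ^\lambda_{m,\alpha}\subseteq\cI^\lambda_{m,\alpha}\subseteq\cD_{m,\alpha}$ as the images of $((\cE_m^\lambda)_{\le\alpha})^+$ and $(\cE_m^\lambda)_{\le\alpha}$, respectively. Both systems are multiplicative and decreasing in $\lambda$. We have $\deg\cJ^\lambda_{m,\alpha}\ge0$. If a global section of $\cE^\lambda_m$ has leading exponent $\alpha$, then its leading coefficient lies in $\cJ^\lambda_{m,\alpha}$. The kernel of $((\cE_m^\lambda)_{\le\alpha})^+\to\cJ^\lambda_{m,\alpha}$ is a subsheaf of $(\cE_m^\lambda)_{<\alpha}$, so its degree is at most $\deg((\cE_m^\lambda)_{<\alpha})^+$. Summing over $\alpha$, we get
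\begin{equation}\label{e-HN}
\deg\cE_m^\lambda\le\deg(\cE_m^\lambda)^+\le\sum_\alpha\deg\cJ^\lambda_{m,\alpha}.
\end{equation}

Let $\Box\subseteq\Box'\subseteq P\times\bR_{\ge0}$ be the closures of the sets of points $(\alpha/m,\lambda/m)$ with $\cJ^\lambda_{m,\alpha}\ne0$, respectively $\cI^\lambda_{m,\alpha}\neq0$. They are compact and convex. For $\lambda\le m$, \eqref{e-HN} gives
\begin{equation}\label{e-low}
\sum_\alpha\deg\cJ^\lambda_{m,\alpha}\ge m^n\int_Pp+o(m^n),
\end{equation}
whereas $\deg\cJ^\lambda_{m,\alpha}\le mp(\alpha/m)$. It follows that $\Box\supseteq P\times[0,1]$, so
\[
\Box=\{(x,t)\mid x\in P,\ 0\le t\le G(x)\}
\]
for an upper semicontinuous concave function $G$. On a polytope, such functions are continuous \cite{GKR68}.

Let $(x,t)$ be a rational point in the interior of $\Box$. For divisible $m$ we can write $\cJ^{mt}_{m,mx}=\cO_C(J_m)\subseteq K$. The divisors $J_m/m$ increase with respect to divisibility and are bounded by $D(x)$. Denote their limit by $\sum_q\Psi_q(x,t)q$, and its degree by $\psi(x,t)$. By multiplicativity, $\Psi_q$ and $\psi$ are concave, so they extend continuously to the interior of $\Box$. They are non-increasing in $t$. We extend $\psi$ to $\Box$ by taking limits along segments from the interior. Then $\psi$ is upper semicontinuous, $0\le\psi(x,t)\le p(x)$, and multiplicativity gives
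\begin{equation}\label{e-psi}
\deg\cJ^\lambda_{m,\alpha}\le m\psi(\alpha/m,\lambda/m)\quad\text{whenever }(\alpha/m,\lambda/m)\in\Box .
\end{equation}
By \eqref{e-low} we have $\psi(x,t)=p(x)$ for $0<t<1$, and hence
\begin{equation}\label{e-full}
\Psi_q(x,t)=\Psi_q(x)\quad\text{for }0<t<1.
\end{equation}
Finally we put
\[
H(x)=\int_0^{G(x)}\psi(x,t)\,\rd t\le p(x)G(x).
\]
This is the area of a slice of the convex body under the graph of $\psi$. By the Brunn--Minkowski inequality, $\sqrt H$ is concave. It is upper semicontinuous, hence continuous.

\subsection{Lower bound for the Futaki invariant}

\begin{lem}\label{l-volume}
We have $b_0\ge\int_PH$.
\end{lem}

\begin{proof}
Fix $q\in C$. Taking successively the largest weight $\lambda$, the leading exponent, and the order at $q$ of the leading coefficient defines (up to signs) a valuation of $\bC(\cY)$ with value group $\bZ^{n+1}$. For rational $\epsilon>0$, let $\Delta_\epsilon$ be the corresponding Okounkov body of the big and nef divisor $\cL+\epsilon\rho^*q$. Its volume is $(\cL+\epsilon\rho^*q)^{n+1}/(n+1)!$ (see \cite{KK12, Bou14}), which tends to $b_0$ as $\epsilon\to0$.

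Suppose that $\cJ=\cJ^\lambda_{m,\alpha}\ne0$ and that $\epsilon m\ge2g+1$ is an integer. The twist of a nef bundle by a line bundle of degree at least $2g-1$ has no $H^1$. So the sections of $((\cE^\lambda_m)_{\le\alpha})^+(\epsilon mq)$ map onto a very ample subsystem of $|\cJ(\epsilon mq)|$. High powers of this subsystem are complete. Therefore the fiber of $\Delta_\epsilon$ over $(\alpha/m,\lambda/m)$ has length at least $\deg\cJ/m$. It follows that $\vol(\Delta_\epsilon)\ge\int_\Box\psi=\int_PH$.
\end{proof}

\begin{lem}\label{l-second}
We have
\[
\sum_{\lambda\ge1}\deg\cE_m^\lambda\le m^{n+1}\int_PH+\frac{m^n}2\Big(\int_{\partial P}pG-\sum_q\int_P\kappa_{\Psi_q}G\Big)+o(m^n).
\]
\end{lem}

\begin{proof}
Let $\Sigma\subseteq C$ be the finite support of $D$, and let $\Omega$ be a compact subset of the interior of $\Box$. On $\Omega$ the function $\psi$ has a positive lower bound. Let $m\gg0$, $x=\alpha/m$ and $0<t\le G(x)$. If $\cJ^{\lceil mt\rceil}_{m,\alpha}\neq0$, its divisor is integral. So \eqref{e-psi} and monotonicity in $t$ give
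\[
\deg\cJ^{\lceil mt\rceil}_{m,\alpha}\le m\psi(x,t)-\mathbf 1_\Omega(x,t)\sum_{q\in\Sigma}\{m\Psi_q(x,t)\}.
\]
The right hand side is non-negative, so this also holds when the sheaf is zero. We multiply by $m$, integrate over $t$ and sum over $\alpha$. By \eqref{e-HN}, Lemma \ref{l-sum} and $H\le pG$, it remains to show for each $q\in\Sigma$ that
\begin{equation}\label{e-round}
\sup_\Omega\ \liminf_{m\to\infty}\ m^{-d}\sum_\alpha\int\mathbf 1_\Omega(\alpha/m,t)\,\{m\Psi_q(\alpha/m,t)\}\,\rd t\ \ge\ \frac12\int_P\kappa_{\Psi_q}G .
\end{equation}

We may work over a domain where $\Psi_q(x)$ is affine. There the set $\{\Psi_q(x,t)=\Psi_q(x)\}$ is convex, so its boundary has measure zero. On a box inside this set, the mean of $\{m\Psi_q\}$ tends to $\kappa_{\Psi_q}/2$. On a compact box in the complement, the function $t\mapsto\Psi_q(x,t)$ has a monotone derivative, which is bounded away from zero by \eqref{e-full} and concavity. By a change of variable and the second mean value theorem, the integral of $\{m\Psi_q\}-\frac12$ over $t$ is $O(1/m)$, uniformly in $x$. So on this box the mean tends to $\frac12\ge\kappa_{\Psi_q}/2$. Finite unions of boxes of these two kinds exhaust $\Box$ in measure, which proves \eqref{e-round}.
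\end{proof}

\begin{prop}\label{p-bound}
We have $b_0=\int_PH$ and
\[
a_0\,\Fut(\cX,\cL)\ \ge\ \bF(-G)+|\bar s|\int_P(pG-H)+(2g-2)\,\vol(\Box'\setminus\Box).
\]
\end{prop}

\begin{proof}
The rank of $\cE^\lambda_m$ is the number of $\alpha$ with $\cI^\lambda_{m,\alpha}\ne0$. These triples $(m,\alpha,\lambda)$ form a semigroup containing all lattice points of the cone over $P\times[0,1]$. Hence $\sum_{\lambda\ge1}\rk\cE^\lambda_m=m^n\vol(\Box')+o(m^n)$ by \cite{KK12}. Now \eqref{e-w} and Lemmas \ref{l-volume} and \ref{l-second} give $b_0=\int_PH$ and
\[
2b_1\le\int_{\partial P}pG-\int_P\kappa G-(2g-2)\vol(\Box'\setminus\Box).
\]
Since $\bar s<0$, we have $\bar sb_0=\bar s\int_PpG+|\bar s|\int_P(pG-H)$, and the inequality follows.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Theorem \ref{t-criterion}]
The three terms in Proposition \ref{p-bound} are non-negative, so $(X,L)$ is K-semistable. Suppose that $(\cX,\cL)$ is non-trivial and $\Fut(\cX,\cL)=0$. Then $G$ is affine, $b_0=\int_PpG$, and $\Box'=\Box$ if $g\ge2$. Let $\xi$ be the linear part of $G$. Taking leading terms of global sections, we get
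\begin{equation}\label{e-count}
\dim\cF^\lambda R_m\le\sum_{\alpha\,:\,mG(\alpha/m)\ge\lambda}h^0(\cD_{m,\alpha}).
\end{equation}
After summation over $\lambda\ge1$, both sides are $b_0m^{n+1}+o(m^{n+1})$. So the Duistermaat--Heckman measure is the image of $p\,\rd x/a_0$ under $G$. By Lemma \ref{l-BHJ} we have $\xi\ne0$. Moreover, for each rational $t>0$,
\begin{equation}\label{e-DH}
\dim\cF^{mt}R_m=m^n\int_{G\ge t}p+o(m^n).
\end{equation}

\medskip

We first prove (1). Suppose that no positive multiple of $D(v)$ has a non-zero section. The section ring $\bigoplus_{m,\lambda\ge0}\cF^\lambda R_m$ of $\cL$ has finitely many generators $s_i\in\cF^{\lambda_i}R_{m_i}$. Their leading exponents $\alpha_i$ satisfy $\lambda_i\le m_iG(\alpha_i/m_i)$ and $\alpha_i/m_i\ne v$. Hence there is $\eta>0$ such that
\[
\ell(\alpha)+t\lambda\le m\big(\ell(v)+tG(v)-\eta\big)
\]
holds for $(m,\alpha,\lambda)=(m_i,\alpha_i,\lambda_i)$. It then holds for the leading exponent $\alpha$ of every non-zero element of $\cF^\lambda R_m$. So a neighborhood of $(v,G(v))$ in $\Box$ can be omitted from the count \eqref{e-count}. This gives $b_0<\int_PpG$, a contradiction.

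\medskip

Next we prove (2) when $g\ge2$. The vertex $v$ maximizes $\ell$ on the face where $G$ is minimal. Let $\epsilon>0$, and choose a rational $t\in(G(v),G(v)+\epsilon)$. The set
\[
\Omega_\epsilon=\{x\in P\mid G(x)<t,\ \ell(x)>\ell(v)-\epsilon\}
\]
has positive volume and shrinks to $v$ as $\epsilon\to0$. Let $\cQ$ be the quotient of $\cE_m$ by the sum of $\cE_m^{mt}$ and all $(\cE_m)_{\le\alpha}$ with $\ell(\alpha/m)\le\ell(v)-\epsilon$. It has a filtration with graded pieces $\cD_{m,\alpha}/\cI^{mt}_{m,\alpha}$, where $\ell(\alpha/m)>\ell(v)-\epsilon$.

Since $\Box'=\Box$, we have $\cI^{mt}_{m,\alpha}=0$ if $G(\alpha/m)<t$. The degrees of the sheaves $\cD_{m,\alpha}/\cI^{mt}_{m,\alpha}$ are bounded below by a constant. Their sum over all $\alpha$ with $G(\alpha/m)\ge t$ is
\[
m^n\int_{G\ge t}p-\deg\cE^{mt}_m+o(m^n)=o(m^n),
\]
by \eqref{e-h1} and \eqref{e-DH}. Therefore
\[
\deg\cQ\le m^n\int_{\Omega_\epsilon}p+o(m^n),\qquad\rk\cQ\ge m^{n-1}\vol(\Omega_\epsilon)+o(m^{n-1}).
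\]
As $L$ is ample, so is $L-c\pi^*q$ for a point $q\in C$ and some rational $c>0$. Then $\cE_m(-cmq)$ is globally generated for $m\gg0$, so $\deg\cQ\ge cm\rk\cQ$. Thus the mean of $p$ on $\Omega_\epsilon$ is at least $c$, and letting $\epsilon\to0$ we get $p(v)\ge c$.

\medskip

Finally we prove (2) when $g=1$. We have to exclude that $G(x)=t_0+cx$ with $c>0$. Let $e=p'(0)$. For $m\gg0$ no $\cD_{m,\alpha}$ has $H^1$, and $h^0(\cD_{m,\alpha})=e\alpha$ when $\alpha/m$ is small. For real $\lambda>0$ put
\[
\delta_m(\lambda)=\codim\cF^{\lceil\lambda\rceil}R_m-\sum_{\alpha\,:\,mG(\alpha/m)<\lambda}h^0(\cD_{m,\alpha}).
\]
It is non-negative by \eqref{e-count}. From \eqref{e-RR} and $\bF(G)=\Fut(\cX,\cL)=0$ we obtain
\begin{equation}\label{e-delta}
\int_0^\infty\delta_m(\lambda)\,\rd\lambda=\sum_\alpha mG(\alpha/m)\chi(\cD_{m,\alpha})-w(m)=o(m^2).
\end{equation}

In the notation of Lemma \ref{l-BHJ} we have $t_0=\min\varphi_i$. Let $\fa_k\subseteq\cO_X$ be the ideal defined by the conditions $v_i\ge k$ for all $i$ with $\varphi_i=t_0$. For some $\epsilon>0$,
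\[
\cF^{mt_0+k}R_m=H^0(X,\cO_X(mL)\otimes\fa_k)\qquad(0\le k\le\epsilon m).
\]
By \eqref{e-DH}, for $k=tm$ with $t$ small this subspace has codimension $\frac{e}{2c^2}t^2m^2+o(m^2)$. If the center of one of these $v_i$ contained a curve, ampleness of $L$ would make the coefficient of $m^2$ at least linear in $t$. So all these centers are closed points. The ideal $\fa_k$ contains an $O(k)$-th power of the ideal of these points, and $mL$ separates jets there to an order linear in $m$. After decreasing $\epsilon$, the codimension is therefore $\dim\cO_X/\fa_k$ for $m\gg0$.

On a smooth surface, Lech's inequality \cite{Lec60} says that the colength of a zero-dimensional ideal is at least half its multiplicity. As $\fa_k^j\subseteq\fa_{jk}$, we get
\[
\dim\cO_X/\fa_k\ \ge\ \lim_{j\to\infty}\frac{\dim\cO_X/\fa_k^j}{j^2}\ \ge\ \limsup_{j\to\infty}\frac{\dim\cO_X/\fa_{jk}}{j^2}\ \ge\ \frac{ek^2}{2c^2}.
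\]
Consequently, for some $\epsilon'>0$, all integers $1\le j\le\epsilon'm$ and all $y\in[j-\frac14,j]$,
\[
\delta_m(mt_0+cy)\ge\frac{ey^2}2-e\binom j2\ge\frac{ej}4 .
\]
This contradicts \eqref{e-delta}.
\end{proof}

\section{Admissible divisorial polytopes}\label{s-adm}

In this section, we construct admissible divisorial polytopes which give smooth varieties.

Let $P$ be the polytope of an ample divisor on a smooth projective toric variety $Y$; see \cite{CLS11} for background. For a facet $F$ let $l_F\ge0$ be its primitive affine equation, and for a vertex $v$ let $l_v=\sum_{F\ni v}l_F$. We call a concave rational piecewise affine function $\Psi$ \emph{regular} if the normal fan of
\[
P_\Psi=\{(x,j)\in P\times\bR\mid j\ge-\Psi(x)\}
\]
is smooth and refines the fan of $Y\times\bA^1$. It then defines a smooth toric modification of $Y\times\bA^1$ along the central fiber. Constants are regular. So is $\min(0,l_v-\eta)$ for rational $0<\eta<1$, which corresponds to blowing up a fixed point.

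\subsection{Surfaces}

\begin{prop}\label{p-surface}
Let $g=1$, $P=[0,3]$ and $j\ge1$. Let $Q,Q',Q''$ be disjoint reduced divisors on $C$ of degrees $302j$, $276j$ and $243j$, and let $Q_0$ be non-torsion of degree zero. Then
\[
D(x)=Q_0+xQ-\tfrac12\big((x-1)_++(x-2)_+\big)Q'-(x-1)_+Q''
\]
is admissible, $p$ vanishes only at $0$, and the coefficients of $Q'$ and $Q''$ are regular.
\end{prop}

\begin{proof}
The coefficient of $Q''$ corresponds to blowing up the point at infinity of a fiber. For $Q'$ one also blows up the node of the resulting fiber. So both are regular.

Since $p$ and $\kappa$ are proportional to $j$, we may take $j=1$. The values of $p$ at $0,1,2,3$ are $0,302,223,6$, and $\kappa=138\cdot\mathbf 1_{[1,2]}$. Thus $\int p=528$ and $\int xp=756$. We find $\bar s=(6-138)/528=-\frac14$ and
\[
\bF(h)=6h(3)+\frac14\int_0^3ph-138\int_1^2h,\qquad\bF(x)=18+189-207=0 .
\]
Put $\theta(c)=\bF((c-x)_+)$. Then $\theta(0)=\theta'(0)=\theta(3)=0$ and $\theta'(3)=-6$. The function $\theta''=p/4-\kappa$ is positive on $(0,1)$ and $(2,3)$, and negative on $(1,2)$. So $\theta>0$ on $(0,1]$ and $[2,3)$ by convexity, and then on $[1,2]$ by concavity. For a continuous convex function $h$, the number $\bF(h)$ is the integral of $\theta$ against the measure $h''$. Hence $D$ is admissible.
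\end{proof}

\subsection{Higher dimensions}

\begin{prop}\label{p-higher}
Let $d\ge2$ and let $V$ be a non-empty set of vertices of $P$. There are arbitrarily large $g$, and regular functions $\Psi_i$, such that for any distinct points $q_i$ on a curve of genus $g$:
\begin{enumerate}
\item $D=\sum\Psi_iq_i$ is admissible, and $p$ vanishes exactly on $V$;
\item for each facet $F$, some $\Psi_i$ has a slope which is a positive multiple of $\nabla l_F$;
\item for each $v\in V$, some $\Psi_i$ is non-zero at $v$ and zero at all other vertices.
\end{enumerate}
\end{prop}

The idea is to concentrate $\kappa$ near the barycenter of $\partial P$. For an integer $k\ge2$ put
\[
p_k=\min\big(1,\min_{v\in V}kl_v\big)=1+k\sum_{v\in V}\min(0,l_v-1/k).
\]
This is a sum of regular functions with integral slopes. The following estimate controls the errors caused by resolving singularities.

\begin{lem}\label{l-chord}
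Let $W$ be a finite union of hyperplanes and $W_k\subseteq P$ its $1/k$-neighborhood. There is a constant $c$ such that for all $k\ge2$ and all continuous convex $h\ge0$,
\[
\int_Ph\le c\int_{\partial P}p_kh\qquad\text{and}\qquad\int_{W_k}h\le\frac ck\int_{\partial P}p_kh .
\]
\end{lem}

\begin{proof}
Given $x\in P$, choose a line through $x$ which is parallel to no facet and to no hyperplane of $W$. As $d\ge2$, we can arrange that it meets $P$ only in $x$ if $x$ is a vertex, and that it contains no vertex otherwise. Consider the chords of $P$ which are parallel and close to this line. If $y$ is either endpoint of such a chord, then the chord has length $O(p_2(y))$. Indeed, near a vertex $x$ the length is $O(|y-x|)$, and in the other case $p_2(y)$ is bounded away from zero. The part of the chord inside $W_k$ thus has length $O(\min(1/k,p_2(y)))=O(p_k(y)/k)$.

On a chord, $h$ is at most the sum of its values at the endpoints. Integrating over the chords gives both estimates on a neighborhood of $x$, and finitely many such neighborhoods cover $P$.
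\end{proof}

\begin{proof}[Proof of Proposition \ref{p-higher}]
Let $\sigma$ be the total mass of $\partial P$ and $\bar x$ its barycenter. Call a continuous convex function $h$ \emph{normalized} if $h\ge0$ and $h(\bar x)=0$. Such a function is $O(\epsilon)\int_Ph$ on the $\epsilon$-ball about $\bar x$. By Lemma \ref{l-chord} we can fix an open ball $B\subseteq P$ about $\bar x$ such that
\begin{equation}\label{e-ball}
\sigma\sup_Bh\le\frac14\int_{\partial P}p_kh
\end{equation}
for all normalized $h$ and all $k\ge2$.

Choose rational points $x_0,\dots,x_d\in B$ spanning a simplex with $\bar x$ in its interior, and a primitive vector $e\in N$. Put
\[
\Theta_i(x)=\min\Big(\min_F\frac{A\,l_F(x)}{l_F(x_i)},\ A-\eta+\tfrac12\langle e,x-x_i\rangle\Big),
\]
where $A$ is a large and divisible integer, and $\eta>0$ is small and rational. Then $\Theta_i\ge0$ and $\Theta_i|_{\partial P}=0$. Moreover $\kappa_{\Theta_i}=\frac12\mathbf 1_{B_i}$ for a small polytope $B_i\subseteq B$ around $x_i$. The barycenters of the $B_i$ still span a simplex with $\bar x$ in its interior. So the linear system
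\begin{equation}\label{e-system}
\int_{\partial P}h=\sum_{i=0}^dc_i\int_P\kappa_{\Theta_i}h\qquad(h\text{ affine})
\end{equation}
is non-degenerate, and its solution satisfies $c_i>0$. Let $W$ be a finite union of hyperplanes containing the boundaries of all domains on which the $\Theta_i$ are affine.

Next we make the $\Theta_i$ regular. Take a smooth projective common refinement of the normal fan of $P_{\Theta_i}$ and the fan of $Y\times\bA^1$, which does not subdivide the fan of $Y$. As $Y\times\bA^1$ is smooth, this modification carries a relatively ample exceptional divisor. Hence its fan is the normal fan of $P_{\Theta_i'}$ for some function $\Theta_i'$ on $P$. For rational $0<\epsilon<1$, the Minkowski sum $(1-\epsilon)P_{\Theta_i}+\epsilon P_{\Theta'_i}$ defines a regular function on $P$. Given $k$, if $\epsilon$ is small then this function is uniformly close to $\Theta_i$ and has the same slopes outside $W_k$. Add a small constant to get a positive regular function $\Psi$, and put
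\[
\Theta_{i,k}=\Psi+\sum_{v\in V}\min(0,l_v-\Psi(v)),\qquad\kappa_{i,k}=\kappa_\Psi .
\]
Then $\Theta_{i,k}$ is a sum of regular functions. It vanishes on $V$, and it is non-negative by concavity. We may assume that $|\Theta_{i,k}-\Theta_i|\le1/k$.

Now consider
\[
p=p_k+\sum_ic_{i,k}\Theta_{i,k},\qquad\kappa=\frac1k+\sum_ic_{i,k}\kappa_{i,k},\qquad\bar s=-\frac1k ,
\]
and the functional $\bF$ formed from these data. The vanishing of $\bF$ on affine functions is a linear system for the $c_{i,k}$ with rational coefficients, and it converges to \eqref{e-system} as $k\to\infty$. So for $k\gg0$ it has a positive rational solution, and $c_{i,k}\to c_i$. For $k\gg0$ and all normalized $h$, Lemma \ref{l-chord} and \eqref{e-ball} give
\[
\int_P\kappa h\le\frac1k\int_Ph+(\sigma+o(1))\sup_Bh+\sum_ic_{i,k}\int_{W_k}h\le\frac12\int_{\partial P}p_kh .
\]
Hence $\bF(h)\ge\frac12\int_{\partial P}p_kh$, which is positive unless $h=0$. Every continuous convex function is normalized after subtracting an affine one, so Definition \ref{d-adm}(2) holds.

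Finally, fix $k$ and multiply $p$ and $\kappa$ by a large and divisible integer $A'$. The result comes from a divisorial polytope: we take $2g-2=A'/k$ and repeat each of the regular functions above the appropriate number of times. This proves (1). Property (2) is provided by the slopes of $\Theta_0$, and (3) by the summands of $p_k$.
\end{proof}

\section{Reglued families}\label{s-fam}

In this section, we construct families of triangular models, and we determine their polarizations, isomorphisms and CM line bundles.

\subsection{General setup}

Let $Y_0$ be a smooth projective toric variety, possibly a point, with torus $T_0$ and lattices $M_0$ and $N_0$. Let $\beta_1,\dots,\beta_\nu\in M_0$ be such that each $\chi^{\beta_k}$ extends to a morphism $Y_0\to\bP^1$, and let $A_k$ be its polar divisor. So $\cO(A_k)$ is generated by the sections $1$ and $\chi^{\beta_k}$.

Let $Y$ be the fiber product over $Y_0$ of the projective completions of the line bundles $\cO(A_k)$, with fiber coordinates $y_k$ and divisors at infinity $E_k$. It is toric for $T=T_0\times\bG_m^\nu$, and the $y_k$ are characters. Let $P$ be the polytope of an ample divisor which is a combination of the $E_k$ and of toric divisors pulled back from $Y_0$.

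The vertices of $P$ are the pairs $(y,I)$, where $y\in Y_0$ is a fixed point and $I\subseteq\{1,\dots,\nu\}$ lists the factors in which we take the zero section. Write elements of $N_\bR$ as $(\zeta,c)\in N_{0,\bR}\times\bR^\nu$, and put $\zeta_k=\langle\zeta,\beta_k\rangle$. Let $\sigma_y$ be the negative of the cone of $y$. The function $(\zeta,c)$ has its unique maximum at $(y,I)$ exactly when it is negative on the local toric coordinates there. In this case $\zeta$ lies in the interior of $\sigma_y$, we have $\chi^{\beta_k}(y)=\infty$ if and only if $\zeta_k>0$, and
\begin{equation}\label{e-I}
I=I(\zeta,c):=\{k\mid c_k<\max(0,\zeta_k)\}.
\end{equation}

Fix a non-empty set $V$ of vertices and an admissible divisorial polytope
\[
D(x)=Q_0+|x|\,Q+\sum_i\Psi_i(x)q_i
\]
with $p^{-1}(0)=V$. Here $|x|$ is the total degree in the $y_k$, and $\deg Q_0=0$. If $d=1$ we take $P$, $V=\{0\}$ and $D$ from Proposition \ref{p-surface}. If $d\ge2$ we take $Q=0$ and the $\Psi_i$ from Proposition \ref{p-higher}.

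Let $W_0\to C\times Y_0$ be the fiber product of the projective completions of the line bundles $\cO_C(-Q)\boxtimes\cO(A_k)$. It is a $Y$-bundle over $C$. Using a local parameter at each $q_i$, we modify it by the toric modification attached to $\Psi_i$. This gives a projective $T$-manifold $\pi\colon X_0\to C$ and a $\pi$-ample $\bQ$-line bundle $L_0$ with
\begin{equation}\label{e-X0}
\pi_*\cO_{X_0}(mL_0)=\bigoplus_\alpha\cD_{m,\alpha}\chi^\alpha .
\end{equation}

Cover $C$ by two affine open sets $C'$ and $C''$, with all $q_i\notin C''$. Choose a space $\Lambda$ of \v Cech cocycles which maps isomorphically onto $H^1(C,\cO_C(-Q))$, and put
\[
Z=\bigoplus_{k=1}^\nu\Lambda\otimes\mathrm{span}(1,\chi^{\beta_k}).
\]
For $u=(u_k)\in Z$, we reglue the parts of $X_0$ and $W_0$ over $C'$ and $C''$ by the translation $y_k\mapsto y_k+u_k$. Over $C'\cap C''$ this translation preserves the divisor defining $L_0$. We obtain manifolds $X_u\to W_u\to C\times Y_0$, with $\bQ$-line bundles $L_u$ on $X_u$ and divisors $E_k\subseteq W_u$. They form a smooth projective family over $Z$, which is equivariant for a linear action of $T$ on $Z$.

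Suppose that $\ell=(\zeta^0,c^0)$ is injective on $M$ and satisfies
\begin{equation}\label{e-ell}
c^0_k>\max(0,\zeta^0_k)\quad\text{for all }k.
\end{equation}
Then the translation changes each monomial only by smaller ones. By \eqref{e-X0}, every $(X_u,L_u)$ is a triangular model of $(D,\ell)$.

\subsection{Properties of the family}

\begin{lem}\label{l-ample}
Suppose that for every $(y,I)\in V$ there is $k\in I$ such that the value $u_k(y)\in\Lambda\otimes\cO(A_k)|_y$ is non-zero. Then $L_u$ is ample.
\end{lem}

\begin{proof}
A $T$-invariant subvariety of $X_0$ either lies in a fiber, where $L_0$ is ample, or is the horizontal stratum attached to a face $\Phi$ of $P$. By \eqref{e-X0}, the $L_0$-degree of this stratum is $(\dim\Phi+1)!\int_\Phi p$. Every curve degenerates to a sum of invariant ones, so $L_0$ is nef, and it is big. The union of all subvarieties of $L_0$-degree zero is closed, and its components again have degree zero \cite[Lemma 10.3.6]{Laz04}. This union is $T$-invariant, so it is the disjoint union of the sections $C_v$ attached to the vertices $v\in V$.

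The diagonal $\bG_m\subseteq\bG_m^\nu$ scales $u$, and so degenerates $X_u$ to $X_0$ over $C\times Y_0$. If $L_u$ is not ample, the Nakai--Moishezon criterion gives a subvariety $B\subseteq X_u$ of degree at most zero. Its limit must be supported on some $C_v$, with $v=(y,I)\in V$. Thus $B$ is a curve which maps onto $C\times\{y\}$. For $k\in I$ its image in $W_u$ is disjoint from $E_k$, because this is true of its limit. So the affine bundle on $C\times\{y\}$ with class $u_k(y)$ acquires a section on a finite cover. Taking the trace gives $u_k(y)=0$ for all $k\in I$, a contradiction.
\end{proof}

\begin{lem}\label{l-rigid}
Let $\theta\colon X_u\to X_{u'}$ belong to a connected algebraic family of isomorphisms from $X_u$ to fibers over $Z$ which contains the identity. Then $u'\in T\cdot u$. If the stabilizer of $u$ in $T$ is trivial, so is $\Aut^0(X_u)$.
\end{lem}

\begin{proof}
The map $\theta$ preserves the numerical classes of all divisors defined on the total family. Hence it descends to $W_u$, to each of its $\bP^1$-bundle factors, to $C$ and to $Y_0$. It also preserves each exceptional divisor of $X_u\to W_u$, and so preserves their centers. As $g\ge1$ and the $q_i$ are fixed throughout the connected family, $\theta$ induces the identity of $C$.

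If $d\ge2$, then by Proposition \ref{p-higher}(2) each toric divisor of $Y$, placed in a suitable fiber, is one of these centers. In particular $\theta$ acts on $Y_0$ by an element of $T_0$. If $d=1$, the centers are $519j>\deg Q$ points of $E_1$. In both cases $\theta(E_k)$ and $E_k$ agree over more than $\deg Q$ points of $C$. In the $k$-th ruled surface over any curve $C\times\{y\}$, they give two sections with intersection number $\deg Q$. Therefore $\theta(E_k)=E_k$.

So $\theta$ is given by isomorphisms of affine bundles. Their linear parts, together with the action on $Y_0$, form an element $\tau\in T$. Comparing the classes of the affine bundles gives $u'=\tau\cdot u$. If $\tau=1$, then $\theta$ is a translation by global sections of the $\cO_C(-Q)\boxtimes\cO(A_k)$. For $d=1$ these sections are zero. For $d\ge2$ they are constant along $C$, and they vanish since each zero section is preserved in some fiber.
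\end{proof}

\begin{prop}\label{p-family}
Let $T'\subseteq T$ be a subtorus, and let $U\subseteq Z$ be a locally closed $T'$-invariant subset which is a $T'$-torsor over a variety $S$. Assume that every $u\in U$ satisfies the condition of Lemma \ref{l-ample}, has trivial stabilizer in $T$, and satisfies $U\cap T\cdot u=T'\cdot u$. Then the family descends to a smooth polarized family $f$ over $S$. Its fibers have trivial $\Aut^0$, and it has the properties $(2)$ and $(3)$ of Theorem \ref{t-main1}.
\end{prop}

\begin{proof}
The family descends by equivariance and Lemma \ref{l-ample}, and $\Aut^0$ is trivial by Lemma \ref{l-rigid}. The isomorphisms from a fixed fiber to the fibers over $U$ which preserve the numerical class of the polarization form a scheme of finite type. By Lemma \ref{l-rigid}, each of its connected components maps to a single point of $S$. This proves (2).

The determinant of the cohomology of $mL$ is a $T$-linearized line bundle on the vector space $Z$. It is therefore determined by its weight at the origin, which by \eqref{e-X0} is, up to sign, $\sum_\alpha\chi(\cD_{m,\alpha})\alpha$. So $\det f_*\cO(mL)$ is the image of this weight under a linear map $M_\bQ\to\Pic(S)_\bQ$ independent of $m$. By \eqref{e-RR}, $\lambda_f$ is a multiple of the image of the weight $N\ni\xi\mapsto\bF(\xi)$. This weight is zero because $D$ is admissible.
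\end{proof}

\section{Proof of main results}\label{s-proof}

It remains to choose $Y_0$, $V$ and $U$.

\begin{proof}[Proof of Theorem \ref{t-main1}]
Let $Y_0$ be a point and $\nu=n-1$, so that $Y=(\bP^1)^{n-1}$. Let $V$ consist of all vertices with $I\ne\emptyset$, and choose $Q_0$ so that $D(v)$ is non-torsion for each $v\in V$. The dimension of $\Lambda$ is $302j$ if $n=2$ and $g$ if $n\ge3$, so we may assume that it exceeds $r$. Proposition \ref{p-family} applies to
\[
U=\{(e,\dots,e)\mid0\ne e\in\Lambda\}
\]
and the diagonal subgroup $T'=\bG_m$. It gives a family over the projective space of lines in $\Lambda$, which we restrict to a linear subspace $\bP^r$.

Suppose that a fiber is not K-stable. Choose $\ell$ as in \eqref{e-ell}, and let $\xi=(c_k)$ be given by Theorem \ref{t-criterion}. If some $c_k>0$, then by \eqref{e-I} the function $\ell-t\xi$ is maximal at a vertex of $V$ for $t\gg0$. This contradicts Theorem \ref{t-criterion}(2). Otherwise some $c_k<0$, and $\ell+t\xi$ has its unique maximum at a vertex $v\in V$ for $t\gg0$. As $D(v)$ is non-torsion of degree zero, this contradicts Theorem \ref{t-criterion}(1).
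\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main2}]
We may assume that $S$ has Picard number at least two, since otherwise we can restrict a family from $S\times\bP^1\times\bP^1$. Let $r_1,\dots,r_\nu$ be the primitive generators of the rays of its fan. Call $I\subseteq\{1,\dots,\nu\}$ a \emph{face} if the $r_k$ with $k\in I$ are the ray generators of a cone of this fan. Let $M_0=\Pic(S)$, and let $\beta_k\ne0$ be the classes of the toric divisors. Then
\[
N_{0,\bR}=\Big\{\zeta\in\bR^\nu\ \Big|\ \sum\zeta_kr_k=0\Big\},
\]
which we endow with the maximum norm. By Cox's construction \cite[\S5.1]{CLS11}, the set of $z\in\bC^\nu$ for which $\{k\mid z_k=0\}$ is a face is a $T_0$-torsor over $S$.

Disjoint faces span simplicial cones meeting only at the origin. Hence there is a constant $R>0$ such that for $\zeta\in N_{0,\bR}$,
\begin{equation}\label{e-R}
\{k\mid\zeta_k<-1\}\text{ and }\{k\mid\zeta_k>2\}\text{ are faces}\quad\Longrightarrow\quad|\zeta|\le R .
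\end{equation}
As $S$ is complete, $N_{0,\bR}$ contains vectors with all coordinates negative. Fix two elements $\ell=(\zeta^0,c^0)$, each injective on $M=M_0\oplus\bZ^\nu$ and satisfying
\[
-1<\zeta^0_k<0<c^0_k<1\quad\text{for all }k,
\]
whose components $\zeta^0$ are linearly independent. Choose $Y_0$ so that its fan refines the hyperplanes $\zeta_k=0$, and has such thin cones that
\begin{itemize}
\item[$(*)$] for each fixed point $y$, at least one of the two vectors $\zeta^0$ is not a difference of two elements of $\sigma_y$ of norm at most $R+1$.
\end{itemize}
This is possible, since for a thin cone all these differences lie close to one line.

Call $(\zeta,c)\in N_\bR$ \emph{good} if $I(\zeta,c)$ is a face and $\zeta_k>0$ for all $k\in I(\zeta,c)$. If $(\zeta,c)$ has a unique maximum on $P$, this depends only on the maximizing vertex. Let $V$ be the set of vertices which are not good in this sense. We take the points $q_i$ very general. By Proposition \ref{p-higher}(3), $D(v)-D(v')$ is then non-torsion for all distinct $v,v'\in V$. Fix $0\ne e\in\Lambda$, and let $U$ be the set of all $u$ of the form
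\[
u_k=e\otimes(1+z_k\chi^{\beta_k}),\qquad\{k\mid z_k=0\}\text{ a face}.
\]
At a fixed point $y$, we have $u_k(y)=0$ exactly when $\chi^{\beta_k}(y)=\infty$ and $z_k=0$. So every $u\in U$ satisfies the condition of Lemma \ref{l-ample}. An element of $T$ which sends a point of $U$ into $U$ fixes the terms $e\otimes1$, and so lies in $T_0$. Thus Proposition \ref{p-family} applies with $T'=T_0$ and gives a family over $S$.

\medskip

Let $u\in U$ and $L'\equiv L_u$. The general fiber of $X_u\to C$ is rational, so $L'=L_u+\pi^*Q_1$ for a $\bQ$-divisor $Q_1$ of degree zero. Hence $(X_u,L')$ is a triangular model of the admissible divisorial polytope $D'=D+Q_1$, for either choice of $\ell$. There is at most one vertex $v^*=(y^*,I^*)\in V$ with $D'(v^*)$ torsion. If it exists, we use the $\ell$ which $(*)$ provides for $y^*$; otherwise we use either one. Suppose that $(X_u,L')$ is not K-stable, and let $\xi=(\zeta,c)$ be given by Theorem \ref{t-criterion}.

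By Theorem \ref{t-criterion}(2), $\ell-t\xi$ is good for $t\gg0$. Let $J$ be the face $I(\ell-t\xi)$ for such $t$. Letting $t\to\infty$, we obtain
\begin{equation}\label{e-J}
\zeta_k<0\ \text{ for }k\in J,\qquad c_k\le\min(0,\zeta_k)\ \text{ for }k\notin J .
\end{equation}
Assume that $\ell+t\xi$ is good for some $t>0$. If $t\zeta_k<-1$ and $k\notin J$, then $c^0_k+tc_k$ and $\zeta^0_k+t\zeta_k$ are both negative, which is impossible. So $\{k\mid t\zeta_k<-1\}\subseteq J$. If $t\zeta_k>2$, then $c_k\le0$ by \eqref{e-J}, so $c^0_k+tc_k<1<\zeta^0_k+t\zeta_k$ and $k\in I(\ell+t\xi)$. Subsets of faces are faces, so \eqref{e-R} gives $|t\zeta|\le R$.

Thus if $\zeta\ne0$, then $\ell+t\xi$ is not good for any $t>R/|\zeta|$. If $\zeta=0$, then \eqref{e-J} shows that some $c_k<0$, and $\ell+t\xi$ is not good for $t\gg0$. As $\ell$ is injective on $M$, all but finitely many of these functions have a unique maximum on $P$. By Theorem \ref{t-criterion}(1), the vertex $v^*$ exists and this maximum is attained there.

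If $\zeta=0$, this gives $\zeta^0\in\sigma_{y^*}$. If $\zeta\ne0$, the closed cone $\sigma_{y^*}$ contains $\zeta^0+t\zeta$ for all $t\ge R/|\zeta|$. It then contains both $\zeta'=R\zeta/|\zeta|$ and $\zeta^0+\zeta'$. In either case we contradict the choice of $\ell$. Hence $(X_u,L')$ is K-stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-nonproj}]
Let $S$ be a smooth complete non-projective toric threefold of Picard number four (see \cite{Oda88, FP05}). Theorem \ref{t-main2} gives a family of K-stable manifolds of dimension $12$ over $S$. Its classifying morphism to a coarse moduli space has finite fibers. If the connected component containing the image were quasi-projective, this morphism would be finite, and $S$ would be projective.
\end{proof}

\end{document}
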